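\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\title{Zeros of holomorphic forms on varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand\Vol{\operatorname{Vol}}
\newcommand\Res{\operatorname{Res}}
\newcommand\tr{\operatorname{tr}}
\newcommand\OO{{\mathcal{O}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prbm}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that every holomorphic $(n-1)$-form on a nonsingular projective variety of general type of even dimension $n$ has a zero. Together with the Popa--Schnell theorem on 1-forms, this determines all the degrees in which zeros are unavoidable: they are $1$, $n$ and, for even $n$ only, $n-1$. The proof rests on a projective structure along the kernel foliation of the form. The same structure expresses the volume of a nonsingular minimal variety of even dimension as a sum of residues, provided that the zeros are isolated. It also equips the canonical ring of every 3-fold of general type with $\chi(\OO)\geq 2$ with Rankin--Cohen brackets of all orders.
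\end{abstract}
\maketitle

\section{\bf Introduction}

A variety of general type is usually studied through its pluricanonical forms. Holomorphic forms of intermediate degree carry further birational information, and they have turned out to govern the hardest cases of the explicit theory.

In dimension three, Chen and Chen \cite{CC} proved that $\Vol(V)\geq \frac1{1680}$ and that the pluricanonical map $\Phi_m$ is birational for $m\geq 61$. All the extremal baskets in their tables have $\chi(\OO_V)\geq 2$, which forces the existence of a nonzero holomorphic 2-form. Such forms were used by Luo \cite{Luo} and by Chen--Jiang \cite{CJ}. They are the main tool in the recent proof of the optimal bound $\Vol(V)\geq\frac1{420}$ by Bie, Du and Yu \cite{BDY}.

One would like to know how the general type condition restricts holomorphic forms in any dimension. The first question is the following.

\begin{prbm}\label{P}
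For which pairs $(n,p)$ does every holomorphic $p$-form on every nonsingular projective $n$-fold of general type have a zero?
\end{prbm}

The case $p=n$ is trivial. The case $p=1$ was conjectured by Hacon--Kov\'acs \cite{HK} and Luo--Zhang \cite{LZ}, and it is now a theorem.

\begin{thm}[Popa--Schnell \cite{PS}]\label{PS}
Every holomorphic 1-form on a nonsingular projective variety of general type has a zero.
\end{thm}

In most other degrees there are simple counterexamples.

\begin{exmp}\label{ex}
Let $V$ be a nonsingular ample divisor in an abelian variety of dimension $n+1$. Then $K_V$ is ample.
\begin{itemize}
\item[(1)] If $2\leq p\leq n-2$, then $\Omega_V^p$ is globally generated of rank $\binom np>n$. So a general $p$-form has no zero.
\item[(2)] If $n=2k+1$, take a translation invariant symplectic form $\sigma$ on the abelian variety. It has rank $2k$ on every hyperplane. So the $(n-1)$-form $\sigma^k|_V$ has no zero.
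\end{itemize}
\end{exmp}

What remains is $p=n-1$ with $n$ even, starting with 3-forms on 4-folds. Our main result settles this case.

\begin{thm}\label{M1} (=Theorem \ref{even}) Let $V$ be a nonsingular projective variety of general type of even dimension $n$, and let $L$ be a nef line bundle on $V$. Then every section of $\Omega_V^{n-1}\otimes L$ has a zero. In particular, every holomorphic $(n-1)$-form on $V$ has a zero.
\end{thm}

Combining it with Theorem \ref{PS} and Example \ref{ex}, we get the answer to Problem \ref{P}.

\begin{cor}\label{answer}
Let $1\leq p\leq n$. Every holomorphic $p$-form on every nonsingular projective $n$-fold of general type has a zero if and only if one of the following holds:
\begin{itemize}
\item[(1)] $p=1$;
\item[(2)] $p=n$;
\item[(3)] $p=n-1$ and $n$ is even.
\end{itemize}
\end{cor}

The reason for Theorem \ref{M1} is that the volume is concentrated at the zeros. In the next statement, the form is written locally as $\iota_\delta e$, where $e$ is a frame of $K_V$ and $\delta=\sum a_i\,\partial/\partial x_i$ is a vector field. The holomorphic function $S$ is the coefficient of a projective structure (Definition \ref{ps}).

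\begin{thm}\label{M2} (=Theorem \ref{res}) Let $V$ be a nonsingular projective variety of even dimension $n$ with $K_V$ nef and big. If $\alpha$ is a holomorphic $(n-1)$-form with isolated zeros, then
$$\Vol(V)=\sum_{\alpha(x)=0}\Res_x\begin{bmatrix}(4S)^{n/2}\,dx_1\wedge\cdots\wedge dx_n\\ a_1,\ \dots,\ a_n\end{bmatrix}.$$
\end{thm}

In odd dimension, the method restricts the forms without zeros.

\begin{thm}\label{M3} (=Theorem \ref{odd}) Let $V$ be a nonsingular projective variety of general type of odd dimension $n\geq3$, and let $\alpha$ be a holomorphic $(n-1)$-form without zeros. Then $K_V$ is nef, and the kernel foliation of $\alpha$ has no nonconstant rational first integral.
\end{thm}

The last result allows arbitrary zeros and concerns the canonical ring $R=\bigoplus_m R_m$, where $R_m=H^0(V,mK_V)$.

\begin{thm}\label{M4} (=Theorem \ref{RC}) Let $V$ be a nonsingular projective $n$-fold of general type with a nonzero holomorphic $(n-1)$-form $\alpha$, $n\geq 2$. Then there are bilinear maps
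$$[\ ,\ ]_k\colon R_a\times R_b\longrightarrow R_{a+b+k}\qquad(a,b\geq1,\ k\geq0)$$
which are the Rankin--Cohen brackets of weights $2a$ and $2b$ in suitable coordinates on the leaves of the kernel foliation. This applies to every 3-fold of general type with $\chi(\OO_V)\geq2$.
\end{thm}

\begin{rem}\label{credit}
Projective structures along foliations by curves were studied by Deroin and Guillot \cite{DG}. The cohomological obstruction to their existence, their index theorem, and its consequence for nonsingular foliations in even dimension are due to them. Sections 3.1 and 3.2 below recast what we need from that theory. Our contribution is the observation that the obstruction vanishes for $(n-1)$-forms on minimal varieties of general type, singular ones included, together with the applications above.

The bracket $[\ ,\ ]_1$ is the one used in \cite{BDY}. For $s\in R_a$ on a 3-fold, Yu \cite[Proposition 3.5]{Yu} constructed $[s,s]_2$ modulo $s^2R_2$ and noted its formal likeness to a Rankin--Cohen bracket. That construction suggested Theorem \ref{M4}. For hypersurfaces in symplectic manifolds, the leaves in Theorem \ref{M3} were studied by Hwang--Viehweg \cite{HV} and Abugaliev \cite{Ab}.
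\end{rem}

\begin{rem}
These results fall short of the remaining part of \cite[Open problem 1.1]{CC}, which asks for the optimal birationality bound for 3-folds. We do not improve the known bound.
\end{rem}

Section 2 describes the kernel foliation and shows that a form without zeros forces minimality. Section 3 constructs projective structures and derives a vanishing of intersection numbers. Sections 4 and 5 treat even and odd dimensions respectively. The brackets are constructed in Section 6.

\medskip
The ground field is $\mathbb C$. We use the following conventions:
\begin{itemize}
\item[$\circ$] line bundles are often written additively;
\item[$\circ$] ``$\equiv$'' stands for numerical equivalence;
\item[$\circ$] ``$\iota_\delta$'' stands for contraction with a vector field $\delta$.
\end{itemize}

\section{\bf Preliminaries}

\subsection{The kernel foliation}\label{setup}
Let $V$ be a nonsingular variety of dimension $n$ and $A$ a line bundle on $V$. A {\it twisted vector field} is a nonzero section $v\in H^0(V,T_V\otimes A)$. In a local frame $e$ of $A$ we write $v=\delta\otimes e$, where $\delta$ is a vector field. For another frame $e'$ we always use the notation
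\begin{equation}\label{change}
e'=ue,\qquad \delta'=u^{-1}\delta,\qquad \ell=\delta u/u .
\end{equation}

Contraction gives an isomorphism $T_V\otimes K_V\cong\Omega_V^{n-1}$. Hence a nonzero section $\alpha$ of $\Omega_V^{n-1}\otimes L$ is a twisted vector field with
$$A=K_V+L,$$
and the two have the same zeros. The integral curves of $\delta$ are the leaves of the {\it kernel foliation} of $\alpha$. When there are no zeros, the foliation is nonsingular and its tangent bundle is $-A$.

\subsection{Twisted vector fields without zeros}
We use the theorem of Bogomolov and McQuillan \cite{BM}, in the form of \cite[Theorem 1]{KST}. If the tangent bundle of a nonsingular foliation on a projective manifold is ample on some complete curve, then its leaves are algebraic and rationally connected.

\begin{lem}\label{nef}
Let $V$ be a nonsingular projective variety, and let $v\in H^0(V,T_V\otimes A)$ have no zero. If $A$ is not nef, then the leaves are smooth rational curves with trivial normal bundle. In particular, $A$ is nef when $V$ is of general type.
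\end{lem}
\begin{proof}
If $(A\cdot C)<0$ for some curve $C$, the quoted theorem shows that the closure of each leaf is a rational curve. Since $v$ has no zero, an irreducible invariant curve is smooth and is a single leaf. The Bott connection makes its normal bundle flat, and a flat bundle on $\bP^1$ is trivial. A variety covered by rational curves is not of general type.
\end{proof}

\subsection{Vanishing on the smooth locus of a minimal model}
By \cite{BCHM}, a variety of general type has a minimal model $X$. It is $\bQ$-factorial and terminal, and $K_X$ is nef and big.

\begin{lem}\label{van}
Let $U$ be the smooth locus of $X$. Then $H^1(U,2K_U)=0$.
\end{lem}
\begin{proof}
Kawamata--Viehweg vanishing for Weil divisors \cite[Theorem 2.70]{KM} gives $H^1(X,\OO_X(2K_X))=0$. The sheaf $\OO_X(2K_X)$ is Cohen--Macaulay by \cite[Corollary 5.25]{KM}, and $Z=X\setminus U$ has codimension at least three by \cite[Corollary 5.18]{KM}. Thus $H^2_Z(X,\OO_X(2K_X))=0$. The lemma follows from the local cohomology sequence.
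\end{proof}

\section{\bf Projective structures along the leaves}

Keep the setting of \ref{setup}.

\subsection{Definition and existence}
Write a local section of $A^{-1/2}$ as $ye^{-1/2}=y'{e'}^{-1/2}$, so that $y'=u^{1/2}y$. The square roots are taken locally in the analytic topology. Differentiating twice gives
\begin{align}
\delta'y'&=u^{-1/2}\big(\delta y+\tfrac12\ell y\big),\label{d1}\\
{\delta'}^2y'&=u^{-3/2}\big(\delta^2y+(\tfrac12\delta\ell-\tfrac14\ell^2)y\big).\label{d2}
\end{align}

\begin{defn}\label{ps}
A {\it projective structure} for $v$ assigns a regular function $S$ to each local frame $e$ of $A$ in such a way that, under the change \eqref{change},
\begin{equation}\label{law}
u^2S'=S+\tfrac12\delta\ell-\tfrac14\ell^2 .
\end{equation}
\end{defn}

By \eqref{d2}, the rule \eqref{law} is equivalent to the identity
\begin{equation}\label{op}
({\delta'}^2-S')(u^{1/2}y)=u^{-3/2}(\delta^2-S)y\qquad\text{for all } y.
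\end{equation}
This shows that the rule is compatible with successive changes of frame. In particular, a projective structure also determines $S$ in every analytic frame. The definition makes sense at the zeros of $v$ as well.

\begin{prop}\label{exist}
If $H^1(V,2A)=0$, then $v$ admits a projective structure.
\end{prop}
\begin{proof}
Over a Zariski open set on which $A$ has a frame, we may put $S=0$ in that frame and define $S'$ in all other frames by \eqref{law}. The difference of two projective structures transforms by
$$u^2(S_1'-S_2')=S_1-S_2,$$
so it is a section of $2A$. Conversely, adding a section of $2A$ to a projective structure gives another one. Hence the local projective structures form a torsor under $\OO_V(2A)$. The torsor has a global section when $H^1(V,2A)=0$.
\end{proof}

\subsection{The associated bundle of rank three}
A {\it connection along $v$} on a holomorphic vector bundle $E$ is a $\mathbb C$-linear map $\nabla\colon E\to E\otimes A$ satisfying $\nabla(fs)=s\otimes v(f)+f\nabla s$. In local frames it has the form $\delta+M$ for a holomorphic matrix $M$.

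\begin{lem}\label{bundle}
A projective structure for $v$ determines a holomorphic vector bundle $E$ of rank three and a connection $\delta+M$ along $v$ on $E$, with the following properties:
\begin{itemize}
\item[(i)] $E$ has a filtration by subbundles whose quotients are $A$, $\OO_V$ and $-A$;
\item[(ii)] $\frac12\tr M^2=4S$.
\end{itemize}
\end{lem}
\begin{proof}
For the change \eqref{change}, set
$$g=\begin{pmatrix}u^{1/2}&0\\ \frac12\ell u^{-1/2}&u^{-1/2}\end{pmatrix},
\qquad B=\begin{pmatrix}0&1\\ S&0\end{pmatrix}.$$
By \eqref{d1}, $g$ sends the column $(y,\delta y)$ to $(y',\delta'y')$. The matrices $g$ have determinant one and satisfy the cocycle condition up to sign. So they act by conjugation on trace free matrices and define a vector bundle $E$ with fiber $\mathfrak{sl}_2$. They are triangular, with diagonal characters $u,1,u^{-1}$ on $\mathfrak{sl}_2$. This gives (i).

We check that $u(\delta'-B')g=g(\delta-B)$ as operators on columns $(y,z)$. The first component of each side is $u^{1/2}(\delta y-z)$. The second component of the left side is
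$$u^{-1/2}\Big(\delta z+\tfrac12\ell(\delta y-z)+\big(\tfrac12\delta\ell-\tfrac14\ell^2-u^2S'\big)y\Big).$$
By \eqref{law} it equals
$$u^{-1/2}\big(\delta z-Sy+\tfrac12\ell(\delta y-z)\big),$$
which is the second component of the right side.

Therefore the operators $\delta-\operatorname{ad}B$ glue to a connection along $v$ on $E$. The eigenvalues of $M=-\operatorname{ad}B$ are $0$ and $\pm2\sqrt S$, which gives (ii).
\end{proof}

The next proof is Bott's vanishing argument \cite{Bott} (cf. \cite{DG}).

\begin{prop}\label{bott}
Let $V$ be a nonsingular projective variety of even dimension $n>0$. If $v\in H^0(V,T_V\otimes A)$ has no zero and admits a projective structure, then $A^n=0$.
\end{prop}
\begin{proof}
Take $E$ and $\delta+M$ as in Lemma \ref{bundle}. Since $\delta$ does not vanish, there is locally a holomorphic 1-form $\tau$ with $\iota_\delta\tau=1$. Then $d+M\tau$ is a local connection on $E$ whose contraction with $\delta$ is $\delta+M$. Patch these connections by a partition of unity. We obtain a smooth connection whose matrix $\theta$, in each holomorphic frame, has type $(1,0)$ and satisfies $\iota_\delta\theta=M$.

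The $(1,1)$-part of its curvature is $\Theta=\bar\partial\theta$, and there is no $(0,2)$-part. As $\delta$ and $M$ are holomorphic,
$$\iota_\delta\Theta=-\bar\partial M=0.$$
The Chern roots of $E$ are $A,0,-A$. In a form of top degree only the $(1,1)$-part of the curvature can contribute. So Chern--Weil theory gives
$$A^n=\Big(\frac{\sqrt{-1}}{2\pi}\Big)^n\int_V\big(\tfrac12\tr\Theta^2\big)^{n/2}.$$
The integrand is an $(n,n)$-form killed by contraction with a nowhere vanishing vector field. Hence it is identically zero.
\end{proof}

\section{\bf Varieties of even dimension}

\begin{thm}\label{even} (=Theorem \ref{M1}) Let $V$ be a nonsingular projective variety of general type of even dimension $n$, and let $L$ be a nef line bundle. Then every section of $\Omega_V^{n-1}\otimes L$ has a zero.
\end{thm}
\begin{proof}
Suppose that some section has no zero. By \ref{setup} it is a nowhere vanishing twisted vector field $v$ with $A=K_V+L$. Lemma \ref{nef} shows that $A$ is nef. It is also big, because $K_V$ is big and $L$ is nef. Thus $A^n>0$.

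On the other hand,
$$2A=K_V+(A+L)$$
and $A+L$ is nef and big. Kawamata--Viehweg vanishing gives $H^1(V,2A)=0$. By Proposition \ref{exist}, $v$ admits a projective structure. Then Proposition \ref{bott} gives $A^n=0$, a contradiction.
\end{proof}

For the volume formula we use the residue theorem of Carrell and Lieberman \cite{CL}. Let $V$ be a projective manifold of even dimension $n$, and let $v\in H^0(V,T_V\otimes A)$ have isolated zeros. Let $E$ be a vector bundle with a connection $\delta+M$ along $v$, and let $P$ be an invariant polynomial on matrices, homogeneous of degree $n$. Then the characteristic number defined by $P$ is a sum of Grothendieck residues:
\begin{equation}\label{CL}
\int_VP(E)=\sum_{v(x)=0}\Res_x\begin{bmatrix}P(M)\,dx_1\wedge\cdots\wedge dx_n\\ a_1,\ \dots,\ a_n\end{bmatrix},
\end{equation}
where $\delta=\sum a_i\,\partial/\partial x_i$ near $x$.

\begin{thm}\label{res} (=Theorem \ref{M2}) Let $V$ be a nonsingular projective variety of even dimension $n$ with $K_V$ nef and big. Let $\alpha$ be a holomorphic $(n-1)$-form with isolated zeros. Then $\alpha$ admits a projective structure $S$, and for every such structure
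$$\Vol(V)=\sum_{\alpha(x)=0}\Res_x\begin{bmatrix}(4S)^{n/2}\,dx_1\wedge\cdots\wedge dx_n\\ a_1,\ \dots,\ a_n\end{bmatrix}.$$
\end{thm}
\begin{proof}
Here $A=K_V$ and $H^1(V,2K_V)=0$, so Proposition \ref{exist} applies. Use \eqref{CL} for the bundle of Lemma \ref{bundle} and the polynomial $P(M)=(\frac12\tr M^2)^{n/2}$. By Lemma \ref{bundle}(i), the left side is $K_V^n=\Vol(V)$. By Lemma \ref{bundle}(ii), $P(M)=(4S)^{n/2}$.
\end{proof}

Theorem \ref{even} also applies to foliations that are not given in advance by a form.

\begin{cor}
A nonsingular projective variety of general type, of even dimension and Picard number one, carries no nonsingular holomorphic foliation by curves.
\end{cor}
\begin{proof}
Let $-A\subset T_V$ be the tangent bundle of such a foliation. Its conormal bundle has rank $n-1$ and determinant $K_V-A$. Bott's theorem \cite{Bott} gives $(K_V-A)^n=0$. Since the Picard number is one, $L:=A-K_V\equiv0$. So $L$ is nef, and the foliation is defined by a nowhere vanishing section of $\Omega_V^{n-1}\otimes L$. This contradicts Theorem \ref{even}.
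\end{proof}

\section{\bf Varieties of odd dimension}

\begin{thm}\label{odd} (=Theorem \ref{M3}) Let $V$ be a nonsingular projective variety of general type of odd dimension $n\geq3$, and let $\alpha$ be a holomorphic $(n-1)$-form without zeros. Then
\begin{itemize}
\item[(1)] $K_V$ is nef;
\item[(2)] $(K_V^{n-1}\cdot D)=0$ for every prime divisor $D$ invariant under the kernel foliation;
\item[(3)] the foliation has no nonconstant rational first integral.
\end{itemize}
\end{thm}
\begin{proof}
Statement (1) is Lemma \ref{nef}. It implies $H^1(V,2K_V)=0$, so there is a projective structure $S$.

For (2), choose local analytic coordinates in which $\delta=\partial/\partial x_1$. They show that $D$ is locally the product of a disc with a transverse slice. Let $\mu\colon\widetilde D\to D$ be a functorial resolution \cite{Wl}. It commutes with local analytic isomorphisms and with taking the product with a disc. Hence $v$ lifts to a nowhere vanishing section of $T_{\widetilde D}\otimes\mu^*K_V$.

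The functions $\mu^*S$ satisfy \eqref{law} for the pulled back frames. So they define a projective structure for the lifted field. Since $\dim\widetilde D=n-1$ is even, Proposition \ref{bott} gives $(\mu^*K_V)^{n-1}=0$.

A nonconstant rational first integral would give an invariant prime divisor $D$ through a general point of $V$. The nef and big divisor $K_V$ remains big on such a $D$, contrary to (2). This proves (3).
\end{proof}

\section{\bf Rankin--Cohen brackets on the canonical ring}

Let $V$ be a nonsingular projective $n$-fold of general type with a nonzero holomorphic $(n-1)$-form $\alpha$. Let $X$ be a minimal model of $V$ and $U$ its smooth locus. Holomorphic forms are birational invariants, so $\alpha$ defines a twisted vector field on $U$ with $A=K_U$. Moreover $R_m=H^0(U,mK_U)$. By Lemma \ref{van} and Proposition \ref{exist}, we may fix a projective structure $S$ on $U$.

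The following recursion is taken from Zagier \cite{Z}, and the generating series goes back to Cohen and Kuznetsov. For $s\in R_m$ with $m\geq1$, write $s=fe^m$ in a local frame. Put $f_0=f$, $f_1=\delta f$ and
$$f_{r+1}=\delta f_r+r(r+2m-1)Sf_{r-1}\qquad(r\geq1).$$
Define the formal series
$$F_s(T)=\sum_{r\geq0}\frac{f_r\,T^r}{r!\,(r+2m-1)!}.$$
Equivalently, $F_s$ is the unique formal solution of
\begin{equation}\label{pde}
(T\partial_T^2+2m\partial_T)F=\delta F+STF
\end{equation}
with constant term $f/(2m-1)!$.

\begin{lem}\label{CK}
Under the change \eqref{change}, the series attached to $s$ in the frame $e'$ is
$$G(T)=u^{-m}\exp(-\tfrac12\ell\tau)\,F_s(\tau),\qquad \tau=T/u .$$
\end{lem}
\begin{proof}
The constant term is correct, so it suffices to verify \eqref{pde} in the frame $e'$. Write $F=F_s(\tau)$ and $c=u^{-m-1}\exp(-\frac12\ell\tau)$. Below, $\delta F$ means that $\delta$ acts on the coefficients of $F_s$ only. Using $\delta\tau=-\ell\tau$ and \eqref{law}, we find
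\begin{align*}
(T\partial_T^2+2m\partial_T)G&=c\big(\tau F_{\tau\tau}+2mF_\tau-\ell\tau F_\tau+(\tfrac14\ell^2\tau-m\ell)F\big),\\
\delta'G&=c\big(\delta F-\ell\tau F_\tau+(\tfrac12\ell^2\tau-\tfrac12\tau\,\delta\ell-m\ell)F\big),\\
S'TG&=c\big(S+\tfrac12\delta\ell-\tfrac14\ell^2\big)\tau F.
\end{align*}
By \eqref{pde}, the first line is the sum of the other two.
\end{proof}

\begin{thm}\label{RC} (=Theorem \ref{M4}) Let $s=fe^a\in R_a$ and $t=ge^b\in R_b$ with $a,b\geq1$. For every $k\geq0$, the local expressions
$$[s,t]_k=\sum_{i+j=k}(-1)^i\binom{k+2a-1}{j}\binom{k+2b-1}{i}f_i\,g_j\;e^{a+b+k}$$
define an element of $R_{a+b+k}$. Away from the zeros of $\alpha$, there are local analytic coordinates in which this is the classical Rankin--Cohen bracket of weights $2a$ and $2b$ along the leaves.
\end{thm}
\begin{proof}
The displayed sum is $(k+2a-1)!\,(k+2b-1)!$ times the coefficient of $T^k$ in $F_s(-T)F_t(T)$. By Lemma \ref{CK}, a change of frame replaces this product by
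$$u^{-a-b}F_s(-T/u)F_t(T/u),$$
because the two exponential factors cancel. So the coefficient of $T^k$ is multiplied by $u^{-a-b-k}$, and the local expressions glue. They are polynomials in $f$, $g$, $S$ and their derivatives under $\delta$. Hence they are regular on all of $U$, including the zeros of $\alpha$.

Near a point where $\delta\neq0$, solve $\delta^2y=Sy$ with $y$ a holomorphic unit, and take $u=y^{-2}$. Then \eqref{op} gives $S'=0$. Choose coordinates with $\delta'=\partial/\partial z$. In the frame $e'$ the recursion reduces to repeated differentiation in $z$, and the formula is the classical one.

Finally, a 3-fold with $\chi(\OO_V)\geq2$ has
$$h^{2,0}(V)=\chi(\OO_V)-1+q(V)+p_g(V)>0,$$
so the construction applies to it.
\end{proof}

In Example \ref{ex}(2) the form is a power of a 2-form. We do not know whether this is necessary.

\begin{prbm}
Let $V$ be a nonsingular projective variety of general type of odd dimension $n\geq5$ with a nowhere vanishing holomorphic $(n-1)$-form. Must $V$ carry a nonzero holomorphic 2-form?
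\end{prbm}

\end{document}
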